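\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\fd}{\dim_{\mathrm F}}
\newcommand{\hd}{\dim_{\mathrm H}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Typical conformal fractals are Salem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set is Salem if it carries measures whose Fourier transforms decay as fast as its Hausdorff dimension allows. Many fractals generated by nonlinear dynamics are known to have positive Fourier dimension, and flatness prevents some of them from being Salem, but the true value has been out of reach. We determine it for typical analytic hyperbolic conformal systems in the line and the plane. Here `typical' refers to adding an arbitrarily small random power series to the defining maps.

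We prove that, almost surely: (i) the attractor of an analytic iterated function system on the line is Salem, with no separation condition; (ii) analytic repellers, including the continuations of hyperbolic polynomial Julia sets, are Salem; (iii) the Hausdorff measure on such a repeller has optimal Fourier decay and $L^p$-improving exponents; (iv) any given measure carried along by the perturbation has Fourier dimension equal to its correlation dimension. The proof rests on a property which we call flexibility: finitely many parameters suffice to move the small pieces of a repeller independently, at every location and scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and overview}

Let $\mu$ be a non-zero finite compactly supported Borel measure on $\R^d$. Its \emph{Fourier dimension} $\fd\mu$ is the supremum of those $s$ for which $|\widehat\mu(\xi)|^2|\xi|^s$ is bounded. The Fourier dimension of a Borel set $X$ is the supremum of $\min\{\fd\mu,d\}$ over measures on $X$. It is at most the Hausdorff dimension $\hd X$, and $X$ is \emph{Salem} when the two agree. The corresponding ceiling for a measure is its correlation dimension $\dim_2\mu$, which describes the decay of $\widehat\mu$ in mean square. See \cite{Mat} for background.

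For dynamically defined fractals the Fourier dimension has been approached from two sides. From below, nonlinearity is known to force some polynomial decay. This was proved for continued fractions in \cite{Kau,JS}, for Fuchsian limit sets by Bourgain and Dyatlov \cite{BD}, for self-conformal sets in \cite{SS,ARW,BS,BB}, and for hyperbolic Julia sets by Leclerc \cite{Lec}. The exponents are usually not explicit, and the explicit ones are far from the ceiling. For instance, Lequen and Sahlsten \cite{LS} recently showed that Patterson--Sullivan measures of Fuchsian Schottky groups of dimension $s>1/2$ satisfy
\[
\fd\mu\geq\frac{2s(2s-1)}{(2s+1)(3-s)},
\]
and the right hand side is less than $s/3$. See \cite{BY} for explicit bounds for nonlinear images of self-similar measures. From above, Fraser \cite{Fra} used quantitative flatness to show that many measures on self-affine sets, parabolic Julia sets and Kleinian limit sets are not Salem. In these examples the flatness comes from non-conformality or from parabolicity.

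This leaves the basic case of a conformal, uniformly hyperbolic system. Baker and Banaji \cite[Section 5]{BB} ask for better lower bounds in the analytic setting. Numerical work of Wormell, shown in \cite[Figure 1]{Sah}, suggests that a certain nonlinear version of the middle third Cantor measure may be close to Salem. As far as we know, however, no analytic iterated function system (IFS) on the line was known to have a Salem attractor of dimension strictly between $0$ and $1$.

We show that almost all of them do. Take any analytic IFS on an interval, and add to each map a small power series with independent, absolutely continuous coefficients. The coefficients may decay as fast as we wish. Then the attractor is almost surely Salem, even if there are overlaps (Theorem \ref{ifs}). The same holds for analytic repellers in $\R$ or $\C$, a class which includes hyperbolic polynomial Julia sets (Theorem \ref{main}). For repellers we also treat measures. If $s$ is the dimension of the perturbed repeller and $\mu$ is its Hausdorff measure, then almost surely
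\[
|\widehat\mu(\xi)|\lesssim_\eps|\xi|^{-s/2+\eps}\qquad\text{for all }\eps>0.
\]
This determines the $L^p$-improving range of $\mu$ up to its boundary (Corollary \ref{improving}). Moreover, the image of any fixed measure under the conjugacy almost surely satisfies $\fd\mu=\dim_2\mu$.

The closest earlier results are the random constructions of Salem \cite{Sal}, Kahane \cite{Kah}, Bluhm \cite{Blu} and Ekstr\"om \cite{Eks}. Ekstr\"om showed that a set of dimension $s$ in the line has a $C^r$ diffeomorphic image of Fourier dimension at least $s/r$. This yields Salem attractors of $C^1$ systems, but the bound degenerates as the smoothness grows; see also \cite{ABRS}. These constructions use fresh random variables at each scale. That is not available for an analytic system, since the same maps generate every scale.

Our substitute is to re-use finitely many parameters. At frequency $R$, changing the parameters by about $1/(Rr)$ rearranges each part of the set of diameter $r$ by about $1/R$. If these rearrangements can translate the subpieces independently, then they act as random signs in the Fourier transform. In Section \ref{abstract} we call this property \emph{flexibility} and show that it gives square root cancellation. After recalling some dynamics in Section \ref{background}, we prove in Section \ref{dynamics} that polynomial perturbations of every analytic repeller are flexible. The applications are in Section \ref{examples}.

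Several ingredients are borrowed. The passage from high moments to almost sure decay is due to Salem and Kahane. Induction on scales with a bounded loss at each large step is familiar from \cite{BG}, and was applied to Cantor sets by {\L}aba and Wang \cite{LW}. Perturbing a map in a region with a long return time is a standard device in generic dynamics, used for example by Tsujii \cite{Tsu}.

The number of parameters we need grows as $\eps\to0$. We therefore do not decide whether any explicitly given system is Salem, and we do not treat finite dimensional families such as Schottky groups or $z^2+c$.

\section{Flexibility:~abstract estimates for the Fourier transform}\label{abstract}

\subsection{Definitions and notation}

Throughout, $\K$ is $\R$ or $\C$, identified with $\R^d$ for $d=1$ or $2$, and $\xi\cdot x$ is the real inner product. We put $e(a)=e^{-2\pi ia}$, so that $\widehat\mu(\xi)=\int e(\xi\cdot x)\,d\mu(x)$. We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$ for a constant $C$, and $B(x,r)$ is a closed disc in $\C$. For a complex measure $\mu$ let
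\[
\E(\mu,r)=(|\mu|\times|\mu|)\{(x,y):|x-y|\leq r\}.
\]
This is comparable to $\sum_Q|\mu|(Q)^2$, summed over a grid of cubes of side $r$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{doubling}
\E(\mu,ar)\lesssim a^d\,\E(\mu,r)\qquad(a\geq1).
\end{equation}
For a positive measure, $\dim_2\mu=\liminf_{r\to0}\log\E(\mu,r)/\log r$. The Fourier formula for Riesz energies shows that $\min\{\fd\mu,d\}\leq\dim_2\mu$.

Our parameters $\omega=(\omega_1,\omega_2,\dots)$ lie in an open subset $\mathcal B$ of the complex space $\ell^1$. A parameter is \emph{real} if all of its entries are real. We identify $\C^N$ with the span of the first $N$ coordinates. A property holds for \emph{almost every} $\omega\in\mathcal B$ if the set where it fails is null whenever the $\omega_j$ are independent real random variables with absolutely continuous laws and $\sum_j\|\omega_j\|_{L^\infty}<\infty$.

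Let $\Sigma$ be a compact metric space. A \emph{motion} is a bounded continuous map
\[
\mathcal B\times\Sigma\to\C,\qquad(\omega,x)\mapsto\pi_\omega(x),
\]
which is holomorphic in $\omega$ and injective in $x$, and such that $X_\omega=\pi_\omega(\Sigma)$ lies in $\K$ for real $\omega$. Once a real $\omega$ is fixed, we use the maps
\[
h_t=\pi_{\omega+t}\circ\pi_\omega^{-1},\qquad\dot h_u=\frac{d}{dz}\Big|_{z=0}h_{zu},
\]
both defined on $X_\omega$. Here is our key definition.

\begin{defn}\label{flexible}
A real parameter $\omega$ is \textbf{$(K,L)$-flexible} if there are $r_0>0$, an integer $m\geq1$ and a finite set $\mathcal F$ of finitely supported real sequences with the following property. For $0<r\leq r_0$, every Borel set $E\subseteq X_\omega$ of diameter at most $r$ can be partitioned into at most $L$ \emph{classes}, and each class into at most $m$ Borel \emph{pieces} of diameter at most $r/K$. Moreover, for each piece $E'$ and unit vector $\theta\in\K$ there are $u\in\mathcal F$ and an affine function $A:\R^d\to\R$ such that
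\begin{equation}\label{move}
|\theta\cdot\dot h_u-r1_{E'}-A|\leq r/m^2\quad\text{on the class containing }E'.
\end{equation}
The motion is \textbf{flexible} if, for every real $\omega\in\mathcal B$ and every $\eps>0$, there are arbitrarily large $K$ for which $\omega$ is $(K,K^\eps)$-flexible.
\end{defn}

Thus, up to an affine term, one piece is translated while the rest of its class stays still. It is essential that $\mathcal F$ does not depend on $E$ or $r$. No bound on $A$ is required.

We will need the usual H\"older estimate for holomorphic motions, which goes back to \cite{MSS}.

\begin{lem}\label{harnack}
Suppose $\mathcal B$ contains the open ball of radius $\rho$ about $\omega$, and let $D$ exceed the diameter of the range of $\pi$. Then, for $\|t\|<\rho/2$ and $x,y\in X_\omega$,
\[
|h_t(x)-h_t(y)|\leq D\,(|x-y|/D)^{1-2\|t\|/\rho}.
\]
\end{lem}

\begin{proof}
For $x\ne y$ and $\|u\|=1$, the function $z\mapsto\log(D/|h_{zu}(x)-h_{zu}(y)|)$ is positive and harmonic for $|z|<\rho$. Apply Harnack's inequality and the bound $(1-a)/(1+a)\geq1-2a$.
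\end{proof}

\subsection{Square root cancellation on average}

Given $N$ and a large frequency $\xi\in\K$, write
\[
R=|\xi|,\qquad\sigma=(\log R)^{-3},\qquad Q_R=[-\sigma,\sigma]^N.
\]
For a power series $b(t,x)=\sum_\alpha t^\alpha b_\alpha(x)$ in $t\in\C^N$ with Borel coefficients, let
\[
\|b\|_*=\sum_\alpha(2\sigma)^{|\alpha|}\sup_x|b_\alpha(x)|.
\]
This norm is submultiplicative, and it does not increase if we take the inner product of each coefficient with a unit vector. If $b$ is holomorphic in $t$ and bounded by $M$ on the polydisc of radius $\tau\geq4\sigma$, then Cauchy's estimates give
\begin{equation}\label{cauchy}
\|b-b(0,\cdot)\|_*\lesssim_N M\sigma/\tau.
\end{equation}

\begin{prop}\label{moment}
Let $\omega$ be a real parameter of a flexible motion, and let $p\geq2$ and $\eps>0$. There is $N$ such that, for all sufficiently large $R=|\xi|$,
\[
\left(\frac1{|Q_R|}\int_{Q_R}\left|\int b(t,x)\,e(\xi\cdot h_t(x))\,d\mu(x)\right|^pdt\right)^{1/p}
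\leq R^\eps\,\|b\|_*\,\E(\mu,1/R)^{1/2}
\]
for all complex measures $\mu$ on $X_\omega$ and all $b$.
\end{prop}

\begin{proof}
Put $C_p=2+e^{4\pi}+\sqrt p$. Choose $K\geq3$ such that $C_p\leq K^{\eps/4}$ and $\omega$ is $(K,K^\eps)$-flexible, and then choose $N$ with $\mathcal F\subseteq\R^N$. Implicit constants may depend on these choices, but not on $\xi$ or $\mu$.

Let $r_k=r_0K^{-k}$ and let $n$ be the least integer with $Rr_n\leq(\log R)^5$. For large $R$ we have $K^n\leq R$ and $1\leq n\leq\log R$. Partition $X_\omega$ into $O(1)$ Borel sets of diameter at most $r_0$, the pieces of level $0$. Applying Definition \ref{flexible} repeatedly gives nested partitions whose pieces of level $k$ have diameter at most $r_k$. Set
\[
[\mu]^2=\sum_{E\text{ of level }n}|\mu|(E)^2,\qquad F_\mu(t)=\int e(\xi\cdot h_t(x))\,d\mu(x).
\]
Let $Q^k=(1+k/n)Q_R$, and normalise Lebesgue measure so that $Q^n=2Q_R$ has mass $1$. Let $M_k$ be the least constant such that
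\[
\|F_\mu\|_{L^p(Q^k)}\leq M_k[\mu]
\]
for all $\mu$ carried by a single piece of level $k$. Clearly $M_n\leq1$. Expanding $b$ and using the triangle inequality, such measures also satisfy
\begin{equation}\label{amplitude}
\left\|\int b(t,x)\,e(\xi\cdot h_t(x))\,d\mu(x)\right\|_{L^p(Q^k)}\leq M_k\|b\|_*[\mu].
\end{equation}
We claim that
\begin{equation}\label{step}
M_k\leq C_pK^{\eps/2}M_{k+1}\qquad(0\leq k<n).
\end{equation}
This gives $M_0\leq R^{3\eps/4}$. Since $[\mu]^2\lesssim(\log R)^{10}\E(\mu,1/R)$ by \eqref{doubling}, the proposition then follows from \eqref{amplitude} with $k=0$.

To prove the claim, fix a piece of level $k$, and write $r=r_k$ and $\theta=\xi/R$. There are at most $K^\eps$ classes. By Cauchy--Schwarz it is enough to show that
\begin{equation}\label{oneclass}
\|F_\mu\|_{L^p(Q^k)}\leq C_pM_{k+1}[\mu]
\end{equation}
when $\mu$ is carried by one class. Let $E_i$ be the pieces of this class, let $\mu_i=\mu|_{E_i}$, and let $u_i$ and $A_i$ be given by \eqref{move}.

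We first remove the affine terms. Choose a set $I_0$ of at most two indices such that the gradients $\nabla A_j$, $j\in I_0$, form a basis of maximal volume for the span of all the $\nabla A_i$. By Cramer's rule, $\nabla A_i=\sum_{j\in I_0}\gamma_{ij}\nabla A_j$ with $|\gamma_{ij}|\leq1$. The pieces indexed by $I_0$ contribute at most $2M_{k+1}[\mu]$ to \eqref{oneclass}. We discard them, and from now on $\mu$ is carried by the remaining pieces, indexed by $I$. On their union, the vectors $u_i'=u_i-\sum_{j\in I_0}\gamma_{ij}u_j$ satisfy
\begin{equation}\label{translate}
|\theta\cdot\dot h_{u_i'}-r1_{E_i}-c_i|\leq3r/m^2\qquad(i\in I)
\end{equation}
for some constants $c_i$. For $a\in\{0,1/2\}^I$ put
\[
u=\sum_{i\in I}a_iu_i',\qquad w_a=\frac{u}{Rr}.
\]
Then $|w_a|\lesssim(\log R)^{-5}$. For large $R$ this gives $|w_a|\leq\sigma/n$, so that $Q^k-w_a\subseteq Q^{k+1}$ and
\begin{equation}\label{shift}
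\|F_\mu\|_{L^p(Q^k)}\leq\|F_\mu(\cdot+w_a)\|_{L^p(Q^{k+1})}.
\end{equation}

Next we compute the effect of this shift on the phase. Fix a point $y$ of the class and, for $x$ in the class, let $g(t,x)=h_t(x)-h_t(y)$. Since $r\geq1/R$, Lemma \ref{harnack} shows that $g=O(r)$ on the polydisc of radius $\tau=1/\log R$. By Cauchy's estimates, the function
\[
H(t,x)=R\big(g(t+w_a,x)-g(t,x)\big)=\frac1r\int_0^1\partial_ug(t+zw_a,x)\,dz
\]
is $O(1/\tau)$ on the polydisc of radius $\tau/2$, and $H(0,x)=r^{-1}\partial_ug(0,x)+O(\sigma/\tau^2)$. Hence \eqref{cauchy} gives
\[
\big\|H-r^{-1}\big(\dot h_u-\dot h_u(y)\big)\big\|_*\lesssim\sigma/\tau^2=1/\log R.
\]
Combining this with \eqref{translate}, for large $R$, real $t$ and $x\in E_i$ we obtain
\[
\xi\cdot h_{t+w_a}(x)=\xi\cdot h_t(x)+a_i+c_a(t)+\beta_a(t,x),\qquad\|\beta_a\|_*\leq2/m,
\]
where $c_a(t)$ is real and independent of $x$ and $i$. Therefore
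\[
|F_\mu(t+w_a)|\leq\Big|\sum_{i\in I}e(a_i)F_{\mu_i}(t)\Big|
+\sum_{i\in I}\left|\int\big(e(\beta_a(t,x))-1\big)\,e(\xi\cdot h_t(x))\,d\mu_i(x)\right|.
\]
We have $\|e(\beta_a)-1\|_*\leq e^{4\pi/m}-1\leq e^{4\pi}/m$. By \eqref{amplitude} at level $k+1$, the second sum has norm at most $e^{4\pi}M_{k+1}[\mu]$ in $L^p(Q^{k+1})$.

Finally, choose $a$ uniformly at random, so that the $e(a_i)$ are independent random signs. The inequalities of Khintchine and Minkowski give
\[
\bigg(\mathbb E_a\Big\|\sum_ie(a_i)F_{\mu_i}\Big\|_{L^p(Q^{k+1})}^p\bigg)^{1/p}
\leq\sqrt p\,\Big(\sum_i\|F_{\mu_i}\|_{L^p(Q^{k+1})}^2\Big)^{1/2}\leq\sqrt p\,M_{k+1}[\mu].
\]
Averaging \eqref{shift} over $a$ now proves \eqref{oneclass}, and hence \eqref{step}.
\end{proof}

\subsection{Almost sure Fourier decay}

Proposition \ref{moment} is not uniform in $\omega$. The next lemma shows that this does not matter. Fix a set $\Xi\subseteq\{|\xi|\geq2\}$ which has $O(R^4)$ points of modulus at most $R$, and which comes within $1/|\xi|$ of every $\xi\in\K$ with $|\xi|\geq2$.

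\begin{lem}\label{bc}
Let $G(\omega,\xi)\geq0$ be a Borel function of the real parameter $\omega\in\mathcal B$ for each $\xi\in\Xi$. Suppose that for every real $\omega$, $p\geq2$ and $\eps>0$ there is $N$ such that
\begin{equation}\label{local}
\frac1{|Q_R|}\int_{Q_R}G(\omega+t,\xi)^p\,dt\leq R^{\eps p}
\end{equation}
for all $\xi\in\Xi$ with $R=|\xi|$ sufficiently large. Then, for almost every $\omega$, we have $G(\omega,\xi)\lesssim_{\omega,\eps}|\xi|^\eps$ on $\Xi$ for every $\eps>0$.
\end{lem}

\begin{proof}
Fix $\eps\in(0,1)$ and $p=5/\eps$. For integers $N,M\geq2$ let $Y_{N,M}$ be the set of real $\omega$ such that $\omega+Q_M\subseteq\mathcal B$ and \eqref{local} holds, with this $N$, whenever $|\xi|\geq M$. These countably many Borel sets cover the real parameters.

Freeze all coordinates after the $N$th, and let $Y$ be the intersection of the resulting slice of $Y_{N,M}$ with a bounded cube in $\R^N$. We can cover $Y$ by $O(\sigma^{-N})$ translates of $Q_R$ centred in $Y$. Thus $\int_YG(\cdot,\xi)^p\lesssim|\xi|^{\eps p}$ for $|\xi|\geq M$, and
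\[
\int_Y\ \sum_{\xi\in\Xi,\ |\xi|\geq M}\big(|\xi|^{-2\eps}G(\cdot,\xi)\big)^p\lesssim\sum_{\xi\in\Xi}|\xi|^{-5}<\infty.
\]
So $G\lesssim|\xi|^{2\eps}$ at Lebesgue almost every point of $Y$. Now apply Fubini's theorem, and take a union of null sets over $N$, $M$ and rational $\eps$.
\end{proof}

\begin{thm}\label{general}
Consider a flexible motion.
\begin{enumerate}
\item Let $\nu$ be a non-zero finite Borel measure on $\Sigma$ and let $\mu_\omega=\pi_\omega\nu$. For almost every $\omega$ and every $\eps>0$,
\begin{equation}\label{sqrt}
|\widehat{\mu_\omega}(\xi)|^2\lesssim_{\omega,\eps}|\xi|^\eps\,\E(\mu_\omega,1/|\xi|)\qquad(|\xi|\geq2).
\end{equation}
In particular, $\min\{\fd\mu_\omega,d\}=\dim_2\mu_\omega$.
\item Let $E\subseteq\Sigma$ be a non-empty Borel set. For almost every $\omega$, the set $\pi_\omega(E)$ is Salem.
\end{enumerate}
\end{thm}

\begin{proof}
For large $R$ and $t\in Q_R$, Lemma \ref{harnack} shows that $h_t$ sends points at distance at most $1/R$ to points at distance at most $2/R$. By \eqref{doubling},
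\begin{equation}\label{energy}
\E(\mu,1/R)\lesssim\E(h_t\mu,1/R)
\end{equation}
for all positive measures $\mu$ on $X_\omega$. Proposition \ref{moment} therefore shows that Lemma \ref{bc} applies to
\[
G(\omega,\xi)=|\widehat{\mu_\omega}(\xi)|\,\E(\mu_\omega,1/|\xi|)^{-1/2}.
\]
This proves \eqref{sqrt} on $\Xi$. It extends to all $\xi$ by \eqref{doubling}, because $\widehat{\mu_\omega}$ is Lipschitz and $\E(\mu_\omega,1/R)\gtrsim R^{-2}$.

For (2), take a countable dense set of real parameters $\omega'$. For each of them, and each positive rational $s<\hd\pi_{\omega'}(E)$, Frostman's lemma gives a compactly supported measure $\nu$ on $E$ with $\dim_2\pi_{\omega'}\nu\geq s$. Almost every $\omega$ satisfies (1) for all of these measures. Fix such an $\omega$ and let $\alpha\in(0,1)$. By Lemma \ref{harnack}, if $\omega'$ is close to $\omega$ then $\pi_{\omega'}\circ\pi_\omega^{-1}$ and its inverse are $\alpha$-H\"older. Hence
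\[
\fd\pi_\omega(E)\geq\alpha\hd\pi_{\omega'}(E)\geq\alpha^2\hd\pi_\omega(E).
\]
Letting $\alpha\to1$ completes the proof.
\end{proof}

\section{Background on conformal dynamics}\label{background}

For a compact set $J\subseteq\C$, let $\widehat J$ be its polynomial hull, that is, the union of $J$ and the bounded components of $\C\setminus J$.

\begin{defn}
Let $J\subseteq\K$ be an infinite compact set. We call $(J,T)$ an \textbf{analytic repeller} if:
\begin{enumerate}
\item $J$ is the boundary of $\widehat J$ in $\C$, and $T$ is holomorphic on a neighbourhood of $\widehat J$ and, if $\K=\R$, takes real values at real points;
\item $T(J)=J$, and $|(T^n)'|\geq c\lambda^n$ on $J$ for all $n\geq0$, where $0<c\leq1<\lambda$;
\item $T|_J$ is topologically mixing, and $J$ has a neighbourhood in which every complete forward orbit lies in $J$.
\end{enumerate}
\end{defn}

The neighbourhood in (1) need not be connected. Attractors of strongly separated analytic conformal IFSs in $\R$ or $\C$ are examples, with $\widehat J=J$. So are Julia sets of hyperbolic polynomials, for which $\widehat J$ is the filled Julia set.

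Write $D_n(x)=|(T^n)'(x)|$ and $C_T=\sup_J|T'|$. We use three standard facts, for which we refer to \cite{Rue,PU}.

\emph{Bounded distortion.} There is $\rho_0\in(0,1)$ such that, for all $x\in J$ and $n\geq0$, the map $T^n$ is holomorphic on $B(x,\rho_0/D_n(x))$ and satisfies
\begin{equation}\label{distortion}
\left|\frac{(T^n)'(z)}{(T^n)'(x)}-1\right|\leq\frac14
\end{equation}
there. In particular, it multiplies distances in this disc by a factor between $\frac34D_n(x)$ and $\frac54D_n(x)$. By the Schwarz lemma, the left hand side of \eqref{distortion} is $O(D_n(x)|z-x|)$.

\emph{Structural stability.} Let $U$ be a bounded open neighbourhood of $\widehat J$ on which $T$ is holomorphic. There is $\eps_0>0$ such that, for $\phi$ holomorphic on $U$ with $\sup_U|\phi|<\eps_0$, there is an injection $\pi_\phi:J\to U$ with
\[
(T+\phi)\circ\pi_\phi=\pi_\phi\circ T.
\]
It is jointly continuous, holomorphic in $\phi$, and equal to the identity for $\phi=0$. The pair $(\pi_\phi(J),T+\phi)$ is again an analytic repeller, which lies in $\R$ if the data are real. Condition (1) persists because $\pi_\phi$ extends to a homeomorphism of $\C$ \cite{Slo}, and because $\widehat J$ has arbitrarily small compact neighbourhoods with connected complement.

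\emph{Hausdorff measure.} Let $s=\hd J$. Then $s>0$, and $s<d$ since $J$ has empty interior in $\K$. The measure $\mu=\mathcal H^s|_J$ is Ahlfors $s$-regular. By the Ruelle--Perron--Frobenius theorem, for $x_0\in J$ there are $c'>0$ and $\vartheta\in(0,1)$ such that
\begin{equation}\label{rpf}
\sum_{x\in J,\ T^nx=x_0}D_n(x)^{-s}g(x)=c'\int g\,d\mu+O(\vartheta^n\|g\|_{\mathrm{Lip}})
\end{equation}
for Lipschitz $g$, where $\|g\|_{\mathrm{Lip}}$ is the sum of the supremum norm and the Lipschitz constant.

We will also use the following form of porosity.

\begin{lem}\label{holes}
There is $c_0>0$ such that, for all $y\in J$ and $0<a\leq\rho_0$, the disc $B(y,a)$ contains a disc of radius $c_0a$ disjoint from $\widehat J$.
\end{lem}

\begin{proof}
For $a$ bounded below, this follows from $J=\partial\widehat J$ and compactness. In general, take the least $n$ with $aD_n(y)\geq\rho_0/C_T$. By \eqref{distortion}, $T^n(B(y,a))$ contains a disc of definite radius about $T^ny$, and hence a disc of definite radius disjoint from $\widehat J$. Its preimage contains a disc of radius comparable to $a$. This misses $\widehat J$, since $T(\widehat J)\subseteq\widehat J$ by the maximum principle.
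\end{proof}

\section{Flexibility from dynamics}\label{dynamics}

\subsection{Infinitesimal motions}

A \emph{family of repellers} is a motion together with maps $T_\omega$, defined near $X_\omega$ and jointly holomorphic in $\omega$ and $z$, such that $\pi_\omega^{-1}\circ T_\omega\circ\pi_\omega$ is independent of $\omega$ and $(X_\omega,T_\omega)$ is an analytic repeller for real $\omega$.

Fix a real $\omega$ and write $(J,T)=(X_\omega,T_\omega)$. Differentiating $T_{\omega+t}\circ h_t=h_t\circ T$ gives
\[
\dot h_u=v+\frac{\dot h_u\circ T}{T'},\qquad\text{where }v=-\frac{\partial_uT_\omega}{T'}.
\]
Since $\dot h_u$ is bounded, iteration yields
\begin{equation}\label{series}
\dot h_u=\Psi v:=\sum_{j\geq0}v_j,\qquad v_j=\frac{v\circ T^j}{(T^j)'}.
\end{equation}
Our task is to choose $v$ so that $\Psi v$ translates a given piece.

In this section implicit constants depend only on $(J,T)$. A \emph{field} is a holomorphic function if $\K=\C$, and a real $C^2$ function if $\K=\R$. We write $\|v\|_{C^2(S)}$ for the supremum of $|v|$, $|v'|$ and $|v''|$ on $S$, and $J_\delta$ for the closed $\delta$-neighbourhood of $J$ in $\K$. Put $\rho_1=c\rho_0/2$. On a small ball, the late terms of \eqref{series} are small and the early terms are nearly affine.

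\begin{lem}\label{terms}
Let $x\in J$, $D=D_n(x)$ and $B=B(x,r)\cap\K$, where $rD\leq\rho_1$.
\begin{enumerate}
\item For $q\geq0$ and $z\in B\cap J$ we have $|v_{n+q}(z)|\lesssim\lambda^{-q}D^{-1}|v(T^{n+q}z)|$.
\item For $1\leq q\leq n$ we have $T^{n-q}B\subseteq B(T^{n-q}x,C_1\lambda^{-q}rD)$, where $C_1=2/c$. On $B$, the function $v_{n-q}$ differs from an affine function by
\[
O\big(\lambda^{-q}r^2D\,\|v\|_{C^2(T^{n-q}B)}\big).
\]
\end{enumerate}
Consequently, for $\delta>0$ there is $C_\delta$ such that, for all $x\in J$ and all sufficiently small $r$ depending on $\delta$,
\begin{equation}\label{zygmund}
\inf_{A\text{ affine}}\ \sup_{J\cap B(x,r)}|\Psi v-A|\leq C_\delta\,r\,\|v\|_{C^2(J_\delta)}.
\end{equation}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{distortion} and expansion. For (2), let $j=n-q$ and $D_j=D_j(x)$. Then $D_j\leq c^{-1}\lambda^{-q}D$, so $rD_j\leq\rho_0/2$, and \eqref{distortion} gives the inclusion. Let $w=1/(T^j)'$. Cauchy's estimates on $B(x,\rho_0/D_j)$ show that, on $B$,
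\[
(T^j)''=O(D_j^2),\qquad w=O(D_j^{-1}),\qquad w'=O(1),\qquad w''=O(D_j).
\]
Hence $|v_j''|\lesssim D_j\|v\|_{C^2(T^jB)}$ on $B$, and Taylor's theorem gives (2).

For \eqref{zygmund}, let $\delta'=\min\{\rho_1,\delta/C_1\}/C_T$ and $r\leq\delta'$. Take the least $n$ with $rD_n(x)\geq\delta'$, and sum (1) and (2) over $q$.
\end{proof}

\subsection{Moving one piece at a time}

A real vector space $\mathcal V$ of fields defined near $J$ is \emph{rich} if the following holds. For each open $V\supseteq\widehat J$ there is $\delta>0$ such that every holomorphic function on $V$, real on $V\cap\R$ if $\K=\R$, is a limit in $C^2(J_\delta)$ of members of $\mathcal V$.

\begin{prop}\label{pieces}
Let $\mathcal V$ be rich, let $K$ be sufficiently large, and let $\eta>0$. There are $r_0>0$ and a finite set $\mathcal F\subseteq\mathcal V$ with the following property. Every Borel set $E\subseteq J$ of diameter at most $r\leq r_0$ can be partitioned into $O(\log K)$ classes, each consisting of at most $100K^2$ Borel pieces of diameter at most $r/K$. For each piece $E'$ and unit vector $\theta\in\K$ there are $v\in\mathcal F$ and an affine map $A:\K\to\K$ such that
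\begin{equation}\label{goal}
|\Psi v-\theta r1_{E'}-A|\lesssim\eta r\quad\text{on the class containing }E'.
\end{equation}
\end{prop}

We will iterate $T$ until $E$ reaches a small fixed size, and place a bump on the image of $E'$. One term of \eqref{series} then translates $E'$. The other terms are harmless provided that orbits take a long time to return to the bump. This fails near short periodic orbits, which accounts for the factor $\log K$.

\begin{proof}
We may assume that $\eta$ is small in terms of $(J,T)$.

\emph{Step 1: model functions.} Consider the grid of squares of side $1/(4K)$ in $\C$. We take $K$ so large that their diameter is less than $c_0/4$. A \emph{pattern} consists of a family of pairwise disjoint closed grid squares meeting $B(0,1)$, a distinguished square $S$ in the family, and a grid vertex $\zeta_0\in B(0,1)$ lying in none of these squares. There are finitely many patterns.

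Given a pattern, the union of its squares with $\{|\zeta|\geq2\}\cup\{\infty\}$ is a compact subset of the Riemann sphere. Its complement is connected and contains $\zeta_0$. By Runge's theorem there is a rational function $b$, whose only pole in the sphere is $\zeta_0$, such that
\[
|b-1|\leq\eta\ \text{ on }S,\qquad|b|\leq\eta\ \text{ on the other squares and on }\{|\zeta|\geq2\}.
\]
Fix one such $b$ for each pattern. There is $\Lambda\geq1$ such that all of them satisfy
\begin{equation}\label{model}
\|b\|_{C^2(\{|\zeta|\geq3\})}\leq2\eta,\qquad\|b\|_{C^2(\{|\zeta-\zeta_0|\geq c_0/2\})}\leq\Lambda.
\end{equation}
Choose an integer $\ell\geq1$ with $\Lambda\lambda^{-\ell}\leq\eta$.

\emph{Step 2: discs with long return times.} Let $C_2=2C_1+3$. Fix $\kappa\in(0,1/C_2)$, depending only on $(J,T)$, with
\[
\frac{1+C_2\kappa}{1-C_2\kappa}<\lambda.
\]
Let $P$ be the set of periodic points in $J$ of period at most $\ell$. It is finite, since these points are repelling and $J$ is compact. Given $\rho>0$, call a disc $B(y,a)$ \emph{good} if $y\in J$ and $0<a\leq\min\{\rho,\kappa\dist(y,P)\}$. We claim that, if $\rho$ is small enough, every good disc satisfies
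\begin{equation}\label{return}
T^q\big(J\cap B(y,C_2a)\big)\cap B(y,C_2a)=\emptyset\qquad(1\leq q\leq\ell).
\end{equation}
Otherwise there are good discs with $a\to0$, and points $z\in J$, such that $z,T^qz\in B(y,C_2a)$. Passing to a subsequence, $q$ is fixed and $y\to y_*$. Then $T^qy_*=y_*$, so $y_*\in P$ and $a\leq\kappa|y-y_*|$. Thus
\[
\frac{|T^qz-y_*|}{|z-y_*|}\leq\frac{1+C_2\kappa}{1-C_2\kappa}<\lambda.
\]
But the left hand side tends to the modulus of the multiplier $(T^q)'(y_*)$, which is at least $\lambda^q$. This proves the claim. Fix such a $\rho$ with $\rho\leq\min\{\eta,\rho_1/(2C_T)\}$, and so small that distinct points of $P$ are more than $10C_T\rho$ apart.

\emph{Step 3: the partition.} Let $E$ have diameter at most $r\leq\rho$, pick $x_1\in E$, and take the least $n$ with $rD_n(x_1)\geq\rho$. Then $rD_n(x_1)\leq C_T\rho$. So \eqref{distortion} applies on $E$, and $T^nE$ has diameter at most $2C_T\rho$. At most one point of $P$ lies within $\rho$ of $T^nE$.

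The points of $E$ mapped to within $\rho/(4K)$ of $P$ form a set of diameter at most $r/K$. We make this a class with a single piece. For it, \eqref{goal} holds with $v=0$ and $A=-\theta r$.

Split the rest of $T^nE$ into $O(\log K)$ sets according to the condition
\[
2^{-i-1}\rho<\min\{\dist(y,P),\rho\}\leq2^{-i}\rho.
\]
The $i$th set has diameter $O(2^{-i}\rho)$. It is therefore covered by $O(1)$ good discs centred in it, of radius
\[
a=\kappa2^{-i-1}\rho\geq\frac{\kappa\rho}{8K}.
\]
Assign each point to one of these discs in a Borel manner. In a disc $B(y,a)$ use the coordinate $\zeta=(z-y)/a$. Cut the set assigned to the disc by the half-open grid squares, and sort the squares into four classes by the parities of their coordinates. Squares in one class have disjoint closures. Pulling back by $T^n$ gives $O(\log K)$ classes in $E$. Each has at most $100K^2$ pieces, and these have diameter at most $r/K$ by \eqref{distortion}.

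\emph{Step 4: the field.} Fix a piece $E'$ in a class belonging to the disc $B(y,a)$. By Lemma \ref{holes} there is a grid vertex $\zeta_0\in B(0,1)$ at distance at least $3c_0/4$ from $(\widehat J-y)/a$. The squares of the non-empty pieces of the class, the square of $E'$, and $\zeta_0$ form a pattern. Let $b$ be its model function. If $\K=\R$, replace $b$ by $\frac12(b(\zeta)+\overline{b(\bar\zeta)})$, which satisfies the same bounds at real points.

Let $x\in E$ be the point with $T^nx=y$, and put $D=D_n(x)$. The class lies in $B=B(x,2a/D)\cap\K$. Define
\[
v(z)=\theta r\,(T^n)'(x)\,b\Big(\frac{z-y}{a}\Big).
\]
We estimate the terms of $\Psi v$ on the class, applying Lemma \ref{terms} to $B$. By bounded distortion and $a\leq\eta$, the $n$th term is
\[
v_n(z)=\theta r\,(1+O(a))\,b\Big(\frac{T^nz-y}{a}\Big)=\theta r1_{E'}(z)+O(\eta r).
\]

Consider the later terms. If $1\leq q\leq\ell$, then $T^{n+q}z\notin B(y,3a)$ by \eqref{return}, so $|v(T^{n+q}z)|\leq2\eta rD$. For all $q$ we have $|v(T^{n+q}z)|\leq\Lambda rD$, since $T^{n+q}z\in J$. Hence
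\[
\sum_{q\geq1}|v_{n+q}(z)|\lesssim(\eta+\Lambda\lambda^{-\ell})\,r\lesssim\eta r.
\]

Now consider the earlier terms. For $1\leq q\leq n$ we have
\[
T^{n-q}B\subseteq B(T^{n-q}x,2C_1\lambda^{-q}a).
\]
If $q\leq\ell$, then $T^{n-q}x\notin B(y,C_2a)$ by \eqref{return}, because $T^q$ maps this point to $y$. So $T^{n-q}B$ misses $B(y,3a)$. If $q>\ell$, then $\lambda^{-q}\leq\eta$ is small, and $T^{n-q}B$ lies within $c_0a/4$ of $J$. By \eqref{model},
\[
\|v\|_{C^2(T^{n-q}B)}\leq
\begin{cases}
2\eta\,rDa^{-2},&q\leq\ell,\\
\Lambda\,rDa^{-2},&q>\ell.
\end{cases}
\]
Since $B$ has radius $2a/D$, Lemma \ref{terms} (2) shows that $\sum_{j<n}v_j$ differs on $B$ from an affine function by $O((\eta+\Lambda\lambda^{-\ell})r)=O(\eta r)$. Thus $v$ satisfies \eqref{goal}.

\emph{Step 5: finitely many fields suffice.} Let $V$ be the open neighbourhood of $\widehat J$ of radius $c_0\kappa\rho/(32K)$. Every field constructed in Step 4 is holomorphic on $V$ and bounded there by $2C_T\rho\Lambda$, whatever $E$, $r$ and $\theta$ may be. Take $\delta$ from the definition of richness, reduced if necessary so that $J_\delta\subseteq V$. By Montel's theorem these fields form a totally bounded subset of $C^2(J_\delta)$. There is therefore a finite set $\mathcal F\subseteq\mathcal V$, containing $0$, which comes within $\eta/C_\delta$ of each of them. By \eqref{zygmund}, replacing $v$ by a nearby member of $\mathcal F$ preserves \eqref{goal}, provided $r_0\leq\rho$ is small enough.
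\end{proof}

\begin{thm}\label{criterion}
Consider a family of repellers. Suppose that, for each real $\omega$, the space of fields $\partial_uT_\omega/T_\omega'$ with $u$ real and finitely supported is rich. Then the motion is flexible.
\end{thm}

\begin{proof}
Let $K$ be a large integer and $m=100K^2$. Apply Proposition \ref{pieces} with $\eta$ a small multiple of $m^{-2}$. Taking the inner product with $\theta$ in \eqref{goal} and using \eqref{series} gives \eqref{move}. So $\omega$ is $(K,O(\log K))$-flexible.
\end{proof}

\section{Applications and examples}\label{examples}

\subsection{Analytic repellers}

Let $(J,T)$ be an analytic repeller, with $U$ and $\eps_0$ as in Section \ref{background}. Let $p_1,p_2,\dots$ list the monomials $z^k$, $k\geq0$, together with the $iz^k$ if $\K=\C$, each multiplied by a positive constant so that $\sup_U|p_j|\leq1$. For $\|\omega\|<\eps_0$ put
\[
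T_\omega=T+\sum_j\omega_jp_j.
\]
Structural stability provides conjugacies $\pi_\omega:J\to X_\omega$, and this is a family of repellers with $\Sigma=J$.

\begin{thm}\label{main}
For every analytic repeller $(J,T)$ the following hold.
\begin{enumerate}
\item For almost every $\omega$, the repeller $X_\omega$ is Salem. More generally, for each non-empty Borel set $E\subseteq J$, the set $\pi_\omega(E)$ is Salem for almost every $\omega$.
\item For each non-zero finite Borel measure $\nu$ on $J$ and almost every $\omega$, the measure $\mu_\omega=\pi_\omega\nu$ satisfies \eqref{sqrt} and $\fd\mu_\omega=\dim_2\mu_\omega$.
\item For almost every $\omega$, the measure $\mu=\mathcal H^s|_{X_\omega}$, where $s=\hd X_\omega$, satisfies
\[
|\widehat\mu(\xi)|\lesssim_{\omega,\eps}|\xi|^{-s/2+\eps}\qquad(|\xi|\geq2)
\]
for every $\eps>0$. In particular, $\fd\mu=s$.
\end{enumerate}
\end{thm}

\begin{proof}
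Fix a real $\omega$. The derivatives $\partial_uT_\omega$ run through all polynomials over $\K$. Given an open $V\supseteq\widehat{X_\omega}$, take a compact neighbourhood of $\widehat{X_\omega}$ in $U\cap V$ with connected complement. If $v$ is holomorphic on $V$, then $T_\omega'v$ is a uniform limit of polynomials on this neighbourhood, by Runge's theorem. Derivatives converge near $X_\omega$, where $T_\omega'\ne0$. In the real case we take real parts of the coefficients. So Theorem \ref{criterion} applies, and (1) and (2) follow from Theorem \ref{general}, since $\dim_2\mu_\omega\leq\hd X_\omega<d$.

Part (3) needs a further argument, because the pullback of Hausdorff measure to $J$ depends on $\omega$. Fix $x_0\in J$. For $R=|\xi|$ let $n=\lceil(\log R)^2\rceil$, and for $a\in[0,2]$ define
\[
\mu^R_{\omega,a}=\sum_{x\in J,\ T^nx=x_0}|(T_\omega^n)'(\pi_\omega x)|^{-a}\,\delta_{\pi_\omega x}.
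\]
We will apply Lemma \ref{bc} to
\[
G(\omega,\xi)=\max_{a\in[0,2]\cap R^{-2}\mathbb Z}\ \big|\widehat{\mu^R_{\omega,a}}(\xi)\big|\,\E(\mu^R_{\omega,a},1/R)^{-1/2}.
\]
For real $t$ we have $\mu^R_{\omega+t,a}=h_t\big(b(t,\cdot)\,\mu^R_{\omega,a}\big)$, where
\[
b(t,x)=\exp\Big(-a\sum_{j<n}\operatorname{Re}g(t,T_\omega^jx)\Big),\qquad g(t,x)=\log\frac{T'_{\omega+t}(h_tx)}{T_\omega'(x)}.
\]
For fixed $N$, the function $g$ is holomorphic and bounded on a polydisc independent of $R$, and it vanishes at $t=0$. By \eqref{cauchy}, the exponent in $b$ has norm $O(n\sigma)=O(1/\log R)$. So for large $R$ we have $\|b\|_*\leq2$, and $b\geq1/2$ for $t\in Q_R$. By Proposition \ref{moment} and \eqref{energy}, each term in the maximum has $L^p$ average $O(R^\eps)$ over $\omega+Q_R$. The $L^p$ average of $G$ is therefore $O(R^{\eps+2/p})$. Since $\eps$ is arbitrary, and we may increase $p$ by H\"older's inequality, the hypothesis of Lemma \ref{bc} holds.

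Take $\omega$ satisfying the conclusion of that lemma. Let $s=\hd X_\omega$, and let $a$ be a grid point within $R^{-2}$ of $s$. The weights of $\mu^R_{\omega,a}$ and $\mu^R_{\omega,s}$ agree up to factors $1+O(n/R^2)$. Also, $\vartheta^n$ decays faster than any power of $R$. Applying \eqref{rpf} to $x\mapsto e(\xi\cdot x)$ gives
\[
\widehat{\mu^R_{\omega,a}}(\xi)=c'\,\widehat\mu(\xi)+O(1/R).
\]
Applying it to Lipschitz bumps shows that $\mu^R_{\omega,a}$ has bounded total mass and gives mass $O(R^{-s})$ to each ball of radius $1/R$. Hence $\E(\mu^R_{\omega,a},1/R)\lesssim R^{-s}$. This proves (3) for $\xi\in\Xi$, and then for all $\xi$ because $\widehat\mu$ is Lipschitz.
\end{proof}

Part (3) has consequences for the other two problems studied in \cite{Fra}. The deductions are standard.

\begin{cor}\label{improving}
Let $\mu$ and $s$ be as in Theorem \ref{main} (3), and let $\Delta$ be the closed triangle with vertices
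\[
(0,0),\qquad(1,1),\qquad\Big(\frac d{2d-s},\frac{d-s}{2d-s}\Big).
\]
\begin{enumerate}
\item The estimate $\|f*\mu\|_{L^q}\lesssim\|f\|_{L^p}$ holds if $(1/p,1/q)$ is in the interior of $\Delta$, and fails if it is outside $\Delta$.
\item The estimate $\|\widehat{f\mu}\|_{L^q}\lesssim\|f\|_{L^2(\mu)}$ holds for $q>(4d-2s)/s$.
\end{enumerate}
\end{cor}

\begin{proof}
Convolution with the Littlewood--Paley piece of $\mu$ at frequency $R$ has norm $O(R^{-s/2+\eps})$ on $L^2$. By Ahlfors regularity it has norm $O(R^{d-s})$ from $L^1$ to $L^\infty$. Interpolating and summing over dyadic $R$ gives the estimate for $q=p'$ and $1/2\leq1/p<d/(2d-s)$. Interpolation with the trivial bounds on $L^1$ and $L^\infty$ gives the interior of $\Delta$.

Conversely, if $f$ is the indicator of a ball of radius $r$, then $f*\mu\gtrsim r^s$ on a set of measure comparable to $r^{d-s}$. This forces $d/p\leq s+(d-s)/q$. The other two sides of $\Delta$ come from duality and from the condition $q\geq p$, which holds for any non-zero translation invariant bounded operator. Part (2) is the theorem of Mockenhaupt \cite{Moc} and Mitsis \cite{Mit}: if $\mu(B(x,r))\lesssim r^\alpha$ and $|\widehat\mu(\xi)|\lesssim|\xi|^{-\beta/2}$, then the estimate holds for $q>2+4(d-\alpha)/\beta$.
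\end{proof}

The flatness obstruction in \cite{Fra} only requires $q\geq2d/s$ in (2). We do not know the sharp restriction exponent for these measures.

\begin{example}
Let $P$ be a hyperbolic polynomial of degree at least $2$, let $Z_0,Z_1,\dots$ be independent and uniformly distributed in the square $[-1,1]^2\subseteq\C$, and let $\delta>0$ be small. The entire function
\[
P(z)+\delta\sum_{k\geq0}Z_k\frac{z^k}{k!}
\]
has a repeller which continues the Julia set of $P$. Almost surely this repeller is Salem. For $P(z)=z^2$ we obtain invariant Jordan curves which are Salem. In contrast, Fraser \cite{Fra} shows that the conformal measure on a parabolic Julia set of dimension $h$, with a parabolic point of petal number $k$, is not Salem if $h<2k/(k+1)$.
\end{example}

\subsection{Self-conformal sets with overlaps}

Let $I\subseteq\R$ be a compact interval. Let $f_1,\dots,f_k$ be real analytic maps from $I$ into its interior, with $0<|f_i'|<1$ on $I$. Extend them to a bounded complex neighbourhood $U$ of $I$, and let $p_j$ be the normalised real monomials as before. Indexing the coordinates of $\omega$ by pairs, put
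\[
f_{i,\omega}=f_i+\sum_j\omega_{i,j}p_j.
\]
We restrict $\omega$ to a ball in $\ell^1$ so small that the above conditions persist for real $\omega$.

\begin{thm}\label{ifs}
For almost every $\omega$, the attractor of $\{f_{1,\omega},\dots,f_{k,\omega}\}$ is Salem.
\end{thm}

It is easy to find strongly separated subsystems of nearly full dimension. However, a perturbation of one generator acts at many places in each long word. We deal with this by inserting a marker.

\begin{proof}
We suppress $\omega$ from the notation, and write $f_w=f_{w_1}\circ\dots\circ f_{w_n}$ for a word $w=w_1\cdots w_n$. Let $W$ be a set of at least two words of a common length $n$, and let $X^W$ be the attractor of $\{f_w:w\in W\}$. For $w\in W$ and $0\leq j\leq n$ put
\[
Z_{w,j}=f_{w_{j+1}\cdots w_n}(X^W).
\]
Call $W$ \emph{marked} at $\omega$ if the sets $Z_{w,0}$ are pairwise disjoint, and there is $j_0\in\{1,\dots,n\}$ such that each $Z_{w,j_0}$ is disjoint from every $Z_{w',j}$ with $j\geq1$ and $(w',j)\ne(w,j_0)$. This is an open condition on the real parameter $\omega$.

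\emph{Step 1: marked subsystems are almost surely Salem.} Suppose $W$ is marked at some real parameter. On a small complex ball about it, the coding maps $W^{\mathbb N}\to X^W$ form a motion. Setting $T_\omega=f_w^{-1}$ near $Z_{w,0}$ makes this a family of repellers. If each $f_i$ is varied in the direction of a polynomial $\phi_i$, then the field $v=-\partial_uT_\omega/T_\omega'$ is given, for $x$ near $X^W$, by
\begin{equation}\label{chain}
v(f_wx)=\sum_{j=1}^nf'_{w_1\cdots w_{j-1}}(f_{w_j\cdots w_n}x)\ \phi_{w_j}(f_{w_{j+1}\cdots w_n}x).
\end{equation}
Any $C^2$ field $v$ near $X^W$ has this form for suitable $\phi_i\in C^2(I)$. Indeed, define $\phi_{w_{j_0}}$ near $Z_{w,j_0}$ so that the term $j=j_0$ equals $v\circ f_w$, and let all the $\phi_i$ vanish near the sets $Z_{w,j}$ with $j\geq1$ and $j\ne j_0$. These requirements are compatible because $W$ is marked, and the neighbourhoods used depend on $v$ only through its domain. Polynomials are dense in $C^2(I)$, so the fields \eqref{chain} form a rich space.

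Now apply Theorems \ref{criterion} and \ref{general}. There are countably many sets $W$, and for each of them countably many balls cover the parameters at which it is marked. So, for almost every $\omega$, the set $X^W$ is Salem for every $W$ marked at $\omega$.

\emph{Step 2: marked subsystems of nearly full dimension exist.} Fix a real $\omega$, let $X$ be the attractor, and let $s=\hd X$. We may assume $s>0$. Let $0<\eps<s/2$. For small $r$, cover $X$ by cylinder intervals $f_w(I)$ of length comparable to $r$. A maximal disjoint subfamily has at least $r^{-s+\eps/2}$ members, and the corresponding words have $O(\log(1/r))$ different lengths. We can therefore choose a set $W_0$ of exactly $\lceil r^{-s+\eps}\rceil$ such words with a common length. By bounded distortion, $|f_w'|$ is comparable to $r$ on $I$ for $w\in W_0$. Hence, if $r$ is small, the Cantor set $X_0=X^{W_0}$ satisfies
\[
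s-2\eps<\hd X_0<s.
\]

Let $\mathcal S$ be the set of suffixes, possibly empty, of concatenations of words from $W_0$. Let $Y=\bigcup_{w\in\mathcal S}f_w(X_0)$. This is a finite union of diffeomorphic images of $X_0$, so it is compact and $\hd Y<s$. If every $f_i$ mapped $Y$ into itself, then $Y$ would contain $X$. So there are a letter $i$, a word $w'\in\mathcal S$ and a point $x\in X_0$ such that
\[
z=f_{iw'}(x)\notin Y.
\]
This condition is open in $x$, and so holds for uncountably many $x\in X_0$. We may thus also arrange that $z$ is not fixed by $f_w$ for any non-empty word $w$. The set
\[
Y'=Y\cup\{f_w(z):w\in\mathcal S\text{ non-empty}\}
\]
is compact, because $\dist(f_w(z),Y)\to0$ as the length of $w\in\mathcal S$ grows. It does not contain $z$.

Let $y$ be the concatenation of the first $l$ words in the $W_0$-coding of $x$. For $l'\geq1$ put
\[
W=\{y\,i\,w'\,y\,w'':w''\in W_0^{l'}\},\qquad j_0=|y|.
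\]
The intervals $f_{w''}(I)$ are pairwise disjoint. Hence so are the sets $Z_{w,0}$, and so are the sets $Z_{w,j_0}$. As $l\to\infty$ the interval $f_y(I)$, which contains $X^W$, shrinks to $x$. The following therefore hold, with errors tending to zero uniformly in $l'$, $w$ and $j$.
\begin{itemize}
\item The set $Z_{w,j_0}$ lies close to $z$.
\item For $0\leq j<j_0$, the set $Z_{w,j}$ lies close to $f_{y'}(z)\in Y'$, where $y'$ is a non-empty suffix of $y$.
\item For $j>j_0$, the word $w_{j+1}\cdots w_n$ belongs to $\mathcal S$, so $Z_{w,j}$ lies close to $Y$.
\end{itemize}
Since $\dist(z,Y')>0$, we can fix $l$ so that $W$ is marked for every $l'$. Each word of $W$ is a fixed prefix followed by an arbitrary element of $W_0^{l'}$. By bounded distortion and Bowen's formula, $\hd X^W\to\hd X_0$ as $l'\to\infty$.

Since $X^W\subseteq X$, the two steps show that almost every $\omega$ satisfies $\fd X\geq\hd X-2\eps$ for every $\eps>0$, as required.
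\end{proof}

Suppose now that the intervals $f_i(I)$ are disjoint. Then no marker is needed, since \eqref{chain} for the original system reads $v\circ f_i=\phi_i$ and these fields form a rich space. The proof of Theorem \ref{main} used only that the family of repellers is flexible. All three parts of that theorem, and Corollary \ref{improving}, therefore hold for small perturbations of such a system.

\begin{example}
Let $Z_{i,k}$ be independent and uniformly distributed in $[-1,1]$, let $\delta>0$ be small, and consider the maps
\[
f_1(x)=\frac x3+\delta\sum_{k\geq0}Z_{1,k}\frac{x^k}{k!},\qquad
f_2(x)=\frac{x+2}3+\delta\sum_{k\geq0}Z_{2,k}\frac{x^k}{k!}
\]
on $[-1,2]$. Almost surely the attractor is a Salem Cantor set, and its Hausdorff measure attains the Fourier dimension. For any fixed weights, the self-conformal measure almost surely has Fourier dimension equal to its correlation dimension. When all the coefficients vanish we recover the middle third Cantor set, which has Fourier dimension zero. So `almost every' cannot be replaced by `every' in Theorems \ref{main} and \ref{ifs}.
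\end{example}

\end{document}
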